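# The Hasse principle for monogenicity fails in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alpöge, Bhargava and Shnidman showed that many cubic and quartic fields are not monogenic although they have no local obstruction to being so. We show that this happens for $S_n$-fields of every degree $n\ge3$ and every signature, and for a positive proportion of fields ordered by their smallest monic defining polynomial. In even degree these fields can also be taken non-binary and of arbitrarily large minimal index.

## 1. Introduction

Fix $n\ge3$ and put
$$N=n(n-1)/2,\qquad d=n(n+1)/2,\qquad h=\lfloor n/2\rfloor .$$
Let $K$ be a number field of degree $n$ and discriminant $D_K$. A generator of $\wedge^n\mathcal O_K$ turns $\alpha\mapsto1\wedge\alpha\wedge\dots\wedge\alpha^{n-1}$ into an integral form $I_K$ of degree $N$, the *index form*. The field is *monogenic* if $\mathcal O_K=\mathbb Z[\alpha]$ for some $\alpha$, that is, if $I_K$ represents $\pm1$ over $\mathbb Z$.

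Following [1, 2], $K$ has *no local obstruction* if, for one of the two choices of generator, $I_K$ represents $1$ over every $\mathbb Z_p$. The Hasse principle for monogenicity would say that such a field is monogenic.

### Previous results

Alpöge, Bhargava and Shnidman [1, 2] proved that the principle fails for a positive proportion of cubic and of quartic fields, ordered by discriminant. In degree 4 they also showed that many unobstructed rings of integers are not *binary*, that is, not the order attached to a binary form. Their proofs use descent on Mordell curves and are special to these two degrees.

In every degree, Scofield and Smith [3, §6] construct non-monogenic fields without common index divisors. Smith [4] extends the construction to make the *minimal index* $\min_\alpha[\mathcal O_K:\mathbb Z[\alpha]]$ arbitrarily large. All these fields have a local obstruction. Nguyen-Dang [5] proved that for $n\ge4$, failures of the principle have density zero among the fields $\mathbb Q(\sqrt[n]m)$ with $m$ squarefree.

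I know of no earlier proof, for any $n\ge5$, that the principle fails for infinitely many $S_n$-fields.

### New results

For $f=x^n+a_1x^{n-1}+\dots+a_n$ put $H(f)=\max|a_i|^{1/i}$. Let $H(K)$ be the least height of a monic integer polynomial defining $K$; this is the $\mathbb A^1$-height of [6]. Translating so that $0\le a_1<n$ shows that $O(Y^{d-1})$ fields of degree $n$ have $H(K)\le Y$.

**Theorem 1.** *Let $n\ge3$ and fix a signature. There are $\gg Y^{d-1}$ $S_n$-fields $K$ of degree $n$ and of this signature with $H(K)\le Y$ such that*

1. *the equation $I_K=1$ is soluble over every $\mathbb Z_p$ and over $\mathbb Q$;*
2. *$K$ is not monogenic.*

*Thus these fields have positive lower density among all fields of degree $n$ ordered by $H$. There are $\gg X^{1/2+1/n}$ of them with $|D_K|\le X$.*

**Theorem 2.** *Let $n\ge4$ be even and $M\ge1$. Theorem 1 remains true with (2) strengthened to: every integral binary $n$-ic form $F$ defining $K$ has $|\operatorname{disc}F|>M^2|D_K|$. In particular, $\mathcal O_K$ is not binary and the minimal index exceeds $M$.*

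For $n\ge5$, I do not prove that a positive proportion of $S_n$-fields fail the principle when ordered by *discriminant*. If other Galois groups are allowed, a simpler argument reaches, in even degree, the conjectured order of magnitude of the number of all fields.

**Theorem 3.** *For even $n\ge4$ there are $\gg X$ fields of degree $n$ with $|D_K|\le X$ that are not monogenic and have no local obstruction.*

### Method

The starting point is the idea of Scofield and Smith [3] that the splitting of a prime constrains all local generators at once. At an Eisenstein prime the index form collapses to a monomial, and a prime that splits too much admits no generator. They use these facts to produce local obstructions.

We use the same rigidity where there is no obstruction. We consider polynomials $f$ with a root $\theta$ of index $q^N$, so that $I_K(\theta/q)=1$. (The obstruction at Eisenstein primes disappears for such indices, as remarked in [5].) A generator $\alpha$ of $\mathcal O_K$, with characteristic polynomial $m_\alpha$, would give a nontrivial 2-Selmer class $f'(\theta)/m_\alpha'(\alpha)$. Rigidity confines this class to local sets so small that the average number of such classes is less than 1.

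Combining small local images with a Selmer average is an idea of Poonen and Stoll [7]. The orbit parametrization and counting method are those of Wood [8], Bhargava–Gross [9] and Shankar–Wang [10]; see also Siad [11]. We need different local conditions from theirs, so we prove the required bound, in the adelic form used by Poonen [12].

## 2. Rigidity of local generators

The first congruence below is the computation of [3, §6].

**Lemma 4.** *Let $\theta$ be a root of an Eisenstein polynomial $f\in\mathbb Z_p[x]$ of degree $n$. Let $\xi=\sum_{i<n}x_i\theta^i$ with $x_i\in\mathbb Z_p$, and let $\iota$ be the determinant of $1,\xi,\dots,\xi^{n-1}$ in the basis $1,\theta,\dots,\theta^{n-1}$. Then*
$$\iota\equiv x_1^N\pmod p,\qquad m_\xi'(\xi)/f'(\theta)\equiv x_1^{n-1}\pmod\theta .$$

*Proof.* In $\mathbb Z_p[\theta]/(p)=\mathbb F_p[\theta]/(\theta^n)$, the element $(\xi-x_0)^i$ equals $x_1^i\theta^i$ plus higher powers of $\theta$. The resulting triangular matrix gives the first congruence. The second ratio is the product of the $n-1$ quotients $(\xi-\xi_j)/(\theta-\theta_j)$ over the other conjugates, and each reduces to $x_1$. ∎

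In odd degree we use primes with exactly $p$ prime divisors of degree one. One more would make $p$ a common index divisor.

**Lemma 5.** *Let $n$ be odd, let $p\le n$ be an odd prime, and put $e=n-p+1$ and $E=\mathbb Q_p^{\,p-1}\times\mathbb Q_p(p^{1/e})$. Suppose that $\alpha$ and $\theta$ both generate the maximal order of $E$, and that $\gamma=m_\theta'(\theta)/m_\alpha'(\alpha)$ has square norm. Then $\gamma$ is a square in $E$.*

*Proof.* The reduction of $m_\alpha$ has $p$ distinct roots in $\mathbb F_p$, with multiplicities $1,\dots,1,e$. So $m_\alpha\equiv(x^p-x)(x-b)^{e-1}$ for some $b$. In a factor $\mathbb Q_p$ where $\alpha$ has residue $a\ne b$, we get $m_\alpha'(\alpha)\equiv-(a-b)^{e-1}$. The same holds for $\theta$. As $e-1$ is even, $\gamma$ is a square in the first $p-1$ factors.

In the last factor $\gamma$ is a unit, because its numerator and denominator both generate the different. If its residue is $u$, the norm condition says that $u^e$ is a square. Hence $u$ is a square. ∎

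## 3. Orbits

Let $k$ be a field of characteristic $0$, and give $k^n$ the form $\langle x,y\rangle=\sum x_iy_{n+1-i}$. Let $G$ be its special orthogonal group. It acts by conjugation on the space $V$ of self-adjoint operators, which has the $d$ coordinates $b_{ij}(T)=\langle e_i,Te_j\rangle$ for $i\le j$. Put $W_i=\operatorname{span}(e_1,\dots,e_i)$, so that $W_i^\perp=W_{n-i}$.

Let $f\in k[x]$ be monic and separable of degree $n$, and let $E=k[x]/(f)=k[\theta]$. Define
$$\mathcal H(E)=\frac{\{(\gamma,s)\in E^\times\times k^\times:\operatorname{Nm}\gamma=s^2\}}{\{(c^2,\operatorname{Nm}c):c\in E^\times\}},\qquad Z(E)=\{c\in E:c^2=1,\ \operatorname{Nm}c=1\},$$
and $B_\gamma(a,b)=\operatorname{Tr}(\gamma ab/f'(\theta))$. Call $(\gamma,s)$ *split* if $B_\gamma$ has a totally isotropic subspace of dimension $h$. Recall Euler's formula:
$$\operatorname{Tr}(\theta^i/f'(\theta))=0\quad(0\le i\le n-2),\qquad \operatorname{Tr}(\theta^{n-1}/f'(\theta))=1.\tag{1}$$

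Suppose $T\in V(k)$ has characteristic polynomial $f$, and choose a cyclic vector $w$. There is a unique $\gamma\in E^\times$ with $\langle a(T)w,b(T)w\rangle=B_\gamma(a,b)$. Put $s=\det(w,Tw,\dots,T^{n-1}w)$. Comparing Gram determinants by means of (1) gives $\operatorname{Nm}\gamma=s^2$. The class $\operatorname{inv}T$ of $(\gamma,s)$ in $\mathcal H(E)$ does not depend on $w$.

**Lemma 6.** *(a) The map $\operatorname{inv}$ is a bijection from the $G(k)$-orbits with characteristic polynomial $f$ to the split classes. Each stabilizer is $Z(E)$.*

*(b) Let $l=n-1-h$. If $f$ is irreducible and $TW_l\subset W_{l+1}$, then $\gamma\in k^\times E^{\times2}$.*

*Proof.* (a) If $(T,w)$ and $(T',w')$ give the same pair $(\gamma,s)$, then $a(T)w\mapsto a(T')w'$ lies in $G(k)$ and conjugates $T$ to $T'$. The commutant of $T$ is $E$, which gives the stabilizer.

Invariants are clearly split. Conversely, if $(\gamma,s)$ is split, then $B_\gamma$ and $\langle\,,\rangle$ have Witt index $h$ and the same determinant modulo squares, so they are isometric. Multiplication by $\theta$ then gives an operator with invariant $(\gamma,\pm s)$. A reflection changes the sign.

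(b) By imposing $l-1$ successive linear conditions on $W_l$, we find $w\ne0$ with $w,Tw,\dots,T^{l-1}w\in W_l$. Then $T^lw\in W_{l+1}$, and so $\langle w,T^iw\rangle=0$ for $i\le n-2$. The vector $w$ is cyclic, and by (1) its $\gamma$ lies in $k$. ∎

For a finite set $A\subset\mathcal H(E)$ define its *mass* to be $\mu(A)=|A|/|Z(E)|$.

**Lemma 7.** *Let $E$ be a product of $\omega$ fields. If the elements $\gamma$ occurring in $A$ lie in at most $m$ square classes, then $\mu(A)\le2^{1-\omega}m$.*

*Proof.* Let $w\in\{1,2\}$ be the number of values of the norm on $\{c:c^2=1\}$. Then $|Z(E)|=2^\omega/w$, and each nonempty fibre of $\mathcal H(E)\to E^\times/E^{\times2}$ has $2/w$ elements. ∎

Fix an invariant top-degree form $dg$ on $G$ over $\mathbb Q$. Let $dT$ and $df$ be the coordinate volume forms on $V$ and on the space of monic polynomials.

**Lemma 8.** *There is $J\in\mathbb Q^\times$ such that, for every local section $\sigma$ of the characteristic polynomial map over the separable locus, the map $(g,f)\mapsto g\sigma(f)g^{-1}$ pulls $dT$ back to $J\,dg\wedge df$.*

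*Proof.* The geometric fibres are orbits with finite stabilizers. So the Jacobian is the value at $\sigma(f)$ of a $G$-invariant function on the separable locus of $V$, defined over $\mathbb Q$ and independent of $\sigma$. We may evaluate it over $\mathbb C$, in an orthonormal basis, at $T=\operatorname{diag}(\theta_i)$.

The commutator with $T$ maps skew matrices to off-diagonal symmetric matrices, with determinant a fixed nonzero multiple of $\prod_{i<j}(\theta_i-\theta_j)$. The map $(\theta_i)\mapsto f$ also has Jacobian a fixed nonzero multiple of this product. The ratio is constant. ∎

## 4. An average bound

Let $S$ be a finite set of places of $\mathbb Q$ containing $2$ and $\infty$. For $v\in S$ choose a monic separable $f_v\in\mathbb Q_v[x]$ of degree $n$, integral if $v$ is finite. Put $E_v=\mathbb Q_v[x]/(f_v)$.

Let $\Theta_v\subset E_v$ be a small closed ball about the class of $x$. The characteristic polynomial maps $\Theta_v$ isomorphically onto a neighbourhood $\Sigma_v$ of $f_v$. For $f\in\Sigma_v$ we identify $\mathbb Q_v[x]/(f)$ with $E_v$ by sending $x$ to the corresponding point of $\Theta_v$. For $p\notin S$, let $\Sigma_p$ be the set of monic $f\in\mathbb Z_p[x]$ of degree $n$ with $p^2\nmid\operatorname{disc}f$.

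Let $\mathcal F(Y)$ be the set of monic $f\in\mathbb Z[x]$ with Galois group $S_n$ such that $f\in\Sigma_p$ for all $p$ and $Y^{-n}f(Yx)\in\Sigma_\infty$. Write $K_f=\mathbb Q(\theta)$ for the field defined by $f$.

We use the sieve of Bhargava, Shankar and Wang [13, Theorem 1.5]. It says that the number of monic $f$ with $H(f)<Y$ and $p^2\mid\operatorname{disc}f$ for some prime $p>P$ is
$$O_\epsilon(Y^{d+\epsilon}/P+Y^{d-1/5+\epsilon}).$$
Moreover $\operatorname{vol}\Sigma_p$ is positive and is $1-O(p^{-2})$, by Yamamura's formula [13, §1]. Apply the estimate with $P=Y^{1/10}$, count residue classes for smaller primes, and use Hilbert irreducibility. This gives
$$|\mathcal F(Y)|\sim Y^d\prod_v\operatorname{vol}\Sigma_v,\tag{2}$$
and the product is positive.

For finite $p\in S$ choose $A_p\subset\mathcal H(E_p)$. Let $A_\infty$ be the set of all split classes in $\mathcal H(E_\infty)$. Let $\nu(f)$ be the number of split classes $(\gamma,s)\in\mathcal H(K_f)$ such that

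- (i) $\gamma\notin\mathbb Q^\times K_f^{\times2}$;
- (ii) $\gamma$ has even valuation at every prime not above $S$;
- (iii) $(\gamma,s)$ maps into $A_p$ for every finite $p\in S$.

**Proposition 9.** *Put $z=1$ for odd $n$ and $z=2$ for even $n$. If the balls $\Theta_v$ are small enough, then*
$$\limsup_{Y\to\infty}\frac1{|\mathcal F(Y)|}\sum_{f\in\mathcal F(Y)}\nu(f)\le2z\prod_{v\in S}\mu(A_v).$$

*Proof.* We use two standard facts. First, $G(\mathbb Q)\backslash G(\mathbb A)$ has Tamagawa measure $2$, and $\prod_p\operatorname{vol}G(\mathbb Z_p)$ converges absolutely [14].

The second is reduction theory [15]. Let $\mathcal T$ be the set of positive diagonal $t\in G(\mathbb R)$ with $t_it_j\ge1$ for $i<j\le n-i$. Let $\rho(t)$ be the product of these $t_it_j$, which are the positive roots. There is a compact $C\subset G(\mathbb A)$ such that nonnegative functions $\Phi$ on the quotient satisfy
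$$\int_{G(\mathbb Q)\backslash G(\mathbb A)}\Phi\,dg\ll\int_{\mathcal T}\sup_{c\in C}\Phi(tc)\,\rho(t)^{-1}d^\times t.\tag{3}$$

*Step 1: test functions at $v\in S$.* For small $\Theta_v$ the square class of $f'(\theta)$ is constant, so the split classes do not depend on $f\in\Sigma_v$. For each split $a\in A_v$ choose $T_a$ with characteristic polynomial $f_v$ and invariant $a$. The inclusion $\Theta_v\subset E_v\cong\mathbb Q_v[T_a]$ gives a section $\sigma_a:\Sigma_v\to V(\mathbb Q_v)$. By continuity its invariant is constantly $a$ when $\Theta_v$ is small.

Choose a compactly supported $\psi_v\ge0$ on $G(\mathbb Q_v)$ of integral $1$, continuous at $\infty$ and locally constant otherwise. Put
$$\phi_v(T)=\frac1{|Z(E_v)|}\sum_a\ \sum_{(g,f):\ g\sigma_a(f)g^{-1}=T}\psi_v(g).$$
If $T$ is conjugate to some $\sigma_a(f)$, its orbital integral $\int\phi_v(g^{-1}Tg)\,dg$ equals $1$. By Lemma 8,
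$$\int\phi_v\,dT\le|J|_v\,\mu(A_v)\operatorname{vol}\Sigma_v.\tag{4}$$

*Step 2: test functions at $p\notin S$.* Fix a large $P$. For $p\le P$, let $\phi_p$ be the indicator function of the $T\in V(\mathbb Z_p)$ with characteristic polynomial in $\Sigma_p$, divided by $\operatorname{vol}G(\mathbb Z_p)$. For $p>P$, let it be the indicator function of $V(\mathbb Z_p)$, divided by the same volume.

Let $f\in\Sigma_p$, so that $R=\mathbb Z_p[\theta]$ is the maximal order of $E=\mathbb Q_p[\theta]$. If the invariant of $T$ has even valuations, choose $w$ so that $\gamma$ is a unit. Then $Rw$ is a self-dual $T$-stable lattice. As $p$ is odd, $G(\mathbb Q_p)$ is transitive on self-dual lattices. So $T$ is conjugate into $V(\mathbb Z_p)$, and its orbital integral is at least $1$.

Conversely, if $T\in V(\mathbb Z_p)$, then $\mathbb Z_p^n$ is free of rank one over $R$. The proof of Lemma 6(a) shows that the $G(\mathbb Z_p)$-orbits inject into the classes with $\gamma\in R^\times$, and that their stabilizers are $Z(E)$.

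Since $n\ge3$ and $p^2\nmid\operatorname{disc}f$, one of the $\omega$ factors of $E$ is unramified. Hence exactly $2^{\omega-1}$ unit square classes have square norm. Lemmas 7 and 8 give
$$\int\phi_p\,dT\le|J|_p\operatorname{vol}\Sigma_p\qquad(p\le P,\ p\notin S).\tag{5}$$

*Step 3: unfolding.* Call $T\in V(\mathbb Q)$ *generic* if its characteristic polynomial is irreducible and its invariant satisfies (i). Put
$$\phi_Y(T)=\phi_\infty(T_\infty/Y)\prod_p\phi_p(T_p),\qquad \Phi_Y(g)=Y^{-d}\sum_{T\text{ generic}}\phi_Y(g^{-1}Tg).$$
By Lemma 6, each class counted by $\nu(f)$ gives a distinct generic orbit, with stabilizer of order $z$. All its local orbital integrals are at least $1$. Therefore
$$Y^{-d}\sum_{f\in\mathcal F(Y)}\nu(f)\le z\int_{G(\mathbb Q)\backslash G(\mathbb A)}\Phi_Y\,dg.\tag{6}$$
For fixed $g$, dropping the genericity condition leaves a Riemann sum. So
$$\limsup_{Y\to\infty}\Phi_Y(g)\le\prod_v\int\phi_v\,dT.\tag{7}$$

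*Step 4: the cusp.* We claim that, uniformly for $Y\ge1$, $t\in\mathcal T$ and $c\in C$,
$$\Phi_Y(tc)\ll\rho(t)\,t_1^{-1/n}.\tag{8}$$
For even $n$ we may interchange $e_h$ and $e_{h+1}$. So in both parities we may assume $t_1\ge\dots\ge t_n$.

There are a fixed integer $D$ and a fixed multiple $\Lambda\ge2$ of $Y$ such that every $T$ contributing to $\Phi_Y(tc)$ satisfies
$$Db_{ij}\in\mathbb Z,\qquad|Db_{ij}|\le\Lambda/(t_it_j).$$
Write $t_i=\Lambda^{u_i}$, so that $u_{n+1-i}=-u_i$. Then $b_{ij}=0$ whenever $u_i+u_j>1$.

If $u_i-u_{i+1}>1$ for some $i<h$, then $TW_i\subset W_i$. If $u_l+u_h>1$, then $TW_l\subset W_{l+1}$. In either case no generic $T$ contributes, by irreducibility or by Lemma 6(b). We may therefore assume
$$u_i-u_{i+1}\le1\quad(i<h),\qquad u_l+u_h\le1.\tag{9}$$
Here $l=h$ for odd $n$ and $l=h-1$ for even $n$.

The number of possible $T$ is
$$\ll\prod_{i\le j}\max(1,\Lambda^{1-u_i-u_j})=\Lambda^d\prod_{i\le j}\Lambda^{\max(0,\,u_i+u_j-1)}.$$
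Hence $\Phi_Y(tc)\ll\rho(t)\Lambda^{\kappa_1+\dots+\kappa_h}$, where
$$\kappa_i=\max(0,2u_i-1)-\sum_{i<j\le n-i}\min(1,u_i+u_j).$$
The sum consists of the terms $\min(1,u_i\pm u_k)$ for $i<k\le h$, together with $\min(1,u_i)$ if $n$ is odd. By (9), $\min(1,u_i\pm u_k)\ge u_{k-1}-u_k$.

- For odd $n$, the sum is therefore at least $2(u_i-u_h)+\min(1,u_i)$. Since $2u_h\le1$, we get $\kappa_i\le-\min(1,u_i)$.
- For even $n$, we have $\kappa_h=0$. If $i<h$, the terms with $k<h$ contribute at least $2(u_i-u_{h-1})$. By (9), the two terms with $k=h$ contribute at least $(u_{h-1}+u_h)+(u_{h-1}-u_h)$. So the sum is at least $2u_i$, and again $\kappa_i\le-\min(1,u_i)$.

Finally, (9) gives $u_1\le n$. Thus $\sum\kappa_i\le-\min(1,u_1)\le-u_1/n$, which proves (8).

*Step 5: conclusion.* The function $t_1^{-1/n}$ is integrable on $\mathcal T$. By (3) and (8), the functions $\Phi_Y$ have an integrable majorant along any sequence $Y\to\infty$. Fatou's lemma with (6) and (7) gives
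$$\limsup_{Y\to\infty} Y^{-d}\sum_{f\in\mathcal F(Y)}\nu(f)\le2z\prod_v\int\phi_v\,dT.$$
Insert (4) and (5), let $P\to\infty$, and use $\prod_v|J|_v=1$ and (2). ∎

## 5. Families with no local obstruction

Choose a prime $q>n$ with $q\equiv-1\pmod{4N}$, and include it in $S$. Let $f_q$ have the roots
$$\begin{cases}0,\ q^N,\ 1,2,\dots,n-2&\text{if $N$ is odd},\\ 0,\ q^{N-2},\ q,\ 1,2,\dots,n-3&\text{if $N$ is even}.\end{cases}$$
In both cases $\sum_{i<j}v_q(\theta_i-\theta_j)=N$. The valuations of the $f_q'(\theta_i)$ are respectively
$$(N,N,0,\dots,0)\qquad\text{and}\qquad(N-1,N-1,2,0,\dots,0).\tag{10}$$
Each list contains both odd and even entries.

Let $f_\infty$ have the desired signature. At every other $p\in S$ we will choose $f_p$ so that $\mathbb Z_p[x]/(f_p)$ is maximal. We take the balls $\Theta_v$ small enough to preserve all these properties. Then, for $f\in\mathcal F(Y)$ and $K=K_f$, the prime $q$ splits completely and
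$$[\mathcal O_K:\mathbb Z[\theta]]=q^N.$$

**Lemma 10.** *Every such $K$ has property (1) of Theorem 1.*

*Proof.* Choose the sign of $I_K$ so that $I_K(\theta)=q^N$. Then $\theta/q$ is a solution over $\mathbb Q$, and over $\mathbb Z_p$ for all $p\ne q$.

On $\mathcal O_K\otimes\mathbb Z_q=\mathbb Z_q^n$, the form $I_K$ is a unit times the Vandermonde determinant. It takes a unit value at $(1,2,\dots,n)$. Scaling multiplies this value by an $N$th power, and swapping two coordinates changes its sign. Since $q\nmid N$, $\gcd(N,q-1)\le2$ and $q\equiv3\pmod4$, every unit of $\mathbb Z_q$ is $\pm$ an $N$th power. So $I_K$ represents $1$ over $\mathbb Z_q$. ∎

The next argument is a simple case of one in [13, §5].

**Lemma 11.** *Each field arises from $O(Y)$ members of $\mathcal F(Y)$.*

*Proof.* Let $f,f^*\in\mathcal F(Y)$ define the same field. Then $f^*$ has a root $q^{-N}\sum_{i<n}c_i\theta^i$ with $c_i\in\mathbb Z$. The roots of both polynomials are $O(Y)$, and those of $f$ are $\gg Y$ apart. Lagrange interpolation gives $c_i=O(Y^{1-i})$, which leaves $O(Y)$ possibilities. ∎

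We have $H(K_f)\ll Y$, $|D_{K_f}|\ll Y^{n(n-1)}$ and $(d-1)/(n(n-1))=1/2+1/n$. By (2) and the last two lemmas, Theorems 1 and 2 reduce to the following task: choose the remaining local data so that a positive proportion of $f\in\mathcal F(Y)$ give fields with property (2) of Theorem 1, or with its strengthening.

## 6. Odd degree

Let $n$ be odd, and let $S$ consist of $\infty$, $q$ and the primes $p\le n$. For odd $p\le n$ take
$$f_p=(x^{n-p+1}-p)\prod_{a=1}^{p-1}(x-a).$$
Take $f_2=x^n-2$ if $n\ge5$, and $f_2=(x-1)(x^2-2)$ if $n=3$.

Suppose that $f\in\mathcal F(Y)$ and $\mathcal O_{K_f}=\mathbb Z[\alpha]$. Put
$$\gamma=f'(\theta)/m_\alpha'(\alpha),\qquad s=q^N.$$
Then $\operatorname{Nm}\gamma=s^2$. By (1) applied to $\alpha$, the span of $1,\alpha,\dots,\alpha^{h-1}$ is totally isotropic for $B_\gamma$, so the class is split. The element $\gamma$ is a unit away from $q$, so (ii) holds. Its valuations above $q$ are given by (10), so (i) holds.

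We now find sets $A_v$, independent of $f$ and $\alpha$, that contain this class. We bound their masses by Lemma 7.

- **At $\infty$.** If the signature is $(r_1,r_2)$, then $2^{r_1-1}$ square classes have positive norm. So $\mu(A_\infty)\le2^{-r_2}\le1$.
- **At $q$.** There are $2^{n-1}$ square classes with valuations (10) and square norm. So $\mu(A_q)\le1$.
- **At odd $p\le n$.** By Lemma 5, $\gamma$ is a square. So $\mu(A_p)\le2^{1-p}$.
- **At $2$, for $n\ge5$.** The field $E_2$ has $2^{n+1}$ unit square classes. As $n$ is odd, the norm maps them onto the four unit square classes of $\mathbb Q_2$. So $\mu(A_2)\le2^{n-1}$.

For $n\ge5$, Proposition 9 shows that the $f$ with $K_f$ monogenic have upper density at most
$$2^{\,n-\tau(n)},\qquad\text{where }\ \tau(n)=\sum_{3\le p\le n}(p-1).$$
We have $\tau(5)=6$ and $\tau(7)=12$. By induction and Bertrand's postulate, for each prime $p\ge7$ the number $\tau(p)$ is at least the next prime. Hence $\tau(n)\ge n+1$ for all odd $n\ge5$, and the upper density is at most $1/2$.

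For $n=3$ we sharpen two of the bounds. First, $\mu(A_\infty)\le3/4$, because in the totally real case one of the four square classes makes $B_\gamma$ definite.

Second, write $\alpha=x_0+x_1\theta+x_2\theta^2$ over $\mathbb Z_2$. The three numbers $x_1+x_2(\theta_i+\theta_j)$ are units, and the sums $\theta_i+\theta_j$ have residues $0,1,1$. So $x_1$ is odd and $y=x_2/x_1$ is even. With $\theta=\theta_1$,
$$\gamma^{-1}=x_1^2\,\bigl(1+y(\theta_1+\theta_2)\bigr)\bigl(1+y(\theta_1+\theta_3)\bigr).$$
For small $\Theta_2$, the square class of this unit depends only on $y\bmod8$. This leaves at most four classes, so $\mu(A_2)\le2$. The upper density is at most $2\cdot\frac34\cdot2\cdot\frac14=\frac34$.

This proves Theorem 1 for odd $n$. ∎

## 7. Even degree

Let $n=2h\ge4$. We prove Theorem 2, which implies Theorem 1 in this case.

We may assume $M\ge n$, and we choose $q>M$. Let $S_0$ consist of $\infty$, $q$ and the primes $p\le M$. Choose distinct primes $p_1,\dots,p_r\equiv1\pmod{8qM!}$, and let $S=S_0\cup\{p_1,\dots,p_r\}$. For finite $p\in S$ other than $q$, take $f_p=x^n-p$.

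For finite $p\in S_0$ take $A_p=\mathcal H(E_p)$. The number $\mu_0=\prod_{v\in S_0}\mu(A_v)$ does not depend on $r$.

Call $f\in\mathcal F(Y)$ *bad* if $K=K_f$ is defined by an integral binary form $F$ with $|\operatorname{disc}F|\le M^2|D_K|$. We may take $F$ primitive. Its discriminant is that of an order of $K$ [16], so $\operatorname{disc}F=j^2D_K$ with $1\le j\le M$.

**The class attached to $F$.** Let $\xi\in K$ be a root of $F(x,1)$. Put $a=F(1,0)$ and $\delta=F_x(\xi,1)=a\,m_\xi'(\xi)$.

Replacing $F$ by $F(kx-y,x)$, with $k\in\mathbb Z$, replaces $a$ by $F(k,1)$ and multiplies $\delta$ by the square $(k-\xi)^{2-n}$. For any prime $p>M$ we can choose $k$ with $p\nmid F(k,1)$. The new root then generates $\mathcal O_K\otimes\mathbb Z_p$, and the new $\delta$ generates the different there. Hence, at all primes above $p>M$, the valuations of $\delta$ and of the different have the same parity. By the Chinese remainder theorem we may also assume that $a$ is prime to $p_1\cdots p_r$.

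Let $\iota$ be the determinant of $1,\xi,\dots,\xi^{n-1}$ in the basis $1,\theta,\dots,\theta^{n-1}$. Comparing discriminants gives
$$a^{n-1}\iota=\pm j/q^N.\tag{11}$$
Put $\gamma=f'(\theta)/\delta$ and $s=a^{-h}\iota^{-1}$. Then $\operatorname{Nm}\gamma=s^2$, and the class is split by (1) applied to $\xi$. The parity statement gives (ii), and together with (10) it gives (i).

Now let $p=p_i$. Write $\xi=\sum x_k\theta^k$ over $\mathbb Z_p$ and put $u=ax_1^{n-1}$. By (11) and Lemma 4, $u$ is a unit and
$$u\gamma\equiv1\pmod\theta,\qquad u^hs\equiv1\pmod p.$$
By Hensel's lemma $(u\gamma,u^hs)=(c^2,\operatorname{Nm}c)$ for some $c\equiv1\pmod\theta$. Therefore
$$(\gamma,s)=(u^{-1},u^{-h})\quad\text{in }\mathcal H(E_p).\tag{12}$$
Note that $|Z(E_p)|=2$, and that $(u,u^h)$ is trivial when $u$ is a square in $\mathbb Z_p^\times$.

**Suppose $h$ is odd.** Then $N$ is odd. By Lemma 4 and (11), $u$ has the same square class as $\pm j/q^N$. This is a square in $\mathbb Z_p$, by quadratic reciprocity and the choice of $p$. So we may take $A_{p_i}$ to consist of the trivial class, with mass $1/2$. Every bad $f$ then has $\nu(f)\ge1$.

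**Suppose $h$ is even.** For $p=p_i$, let $A_p$ be the subgroup $\{(u,u^h):u\in\mathbb Z_p^\times\}$ of $\mathcal H(E_p)$. It has at most two elements, so its mass is at most $1$.

If $\varpi^n=p$, then $\operatorname{Nm}\varpi=-p$. So $(p,p^h)=((\varpi^h)^2,\operatorname{Nm}\varpi^h)$ is trivial. By (12), for every positive divisor $c$ of $p_1\cdots p_r$, the class $(c\gamma,c^hs)$ satisfies (iii). It is also split and satisfies (i) and (ii). These classes are distinct, because $K$ has no quadratic subfield. Every bad $f$ therefore has $\nu(f)\ge2^r$.

In both cases Proposition 9 shows that the bad polynomials have upper density at most $4\mu_02^{-r}$. This is less than $1$ for large $r$, which completes the proofs of Theorems 1 and 2. ∎

## 8. Proof of Theorem 3

Here ramification collapses one *factor* of the index form to a perfect power.

Let $n=2h$. By [13, Theorem 1.1] there is a field $L$ of degree $h$ with $\mathcal O_L=\mathbb Z[\beta]$ and $D_L$ squarefree. For $c\in\mathcal O_L$ put $\eta=1+4c$ and $R_c=\mathcal O_L[y]/(y^2-y-c)$. This ring has discriminant $D_L^2\operatorname{Nm}\eta$. If $(\eta)$ is a proper squarefree ideal, then $R_c$ is the ring of integers of the field $L(\sqrt\eta)$.

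Let $I_c$ be the index form of $R_c$ in the basis $\beta^i,\beta^iy$. Write $\alpha=a+b\sqrt\eta$, and use subscripts for the conjugates of elements of $L$. Computing $\operatorname{disc}\alpha$ gives
$$I_c(\alpha)=\pm D_L^{-1}\prod_i2b_i\prod_{i<j}R_{ij},\tag{13}$$
where
$$R_{ij}=\bigl((a_i-a_j)^2-b_i^2\eta_i-b_j^2\eta_j\bigr)^2-4b_i^2b_j^2\eta_i\eta_j.$$

**Large primes.** If $p\nmid2ND_L$, the $a_i$ and $b_i$ are coordinates over $\overline{\mathbb F}_p$, and $b_1$ divides $I_c$ exactly once. The hypersurfaces $I_c=\pm1$ are therefore geometrically irreducible, by Eisenstein's criterion for $z^N\mp I_c$. They are smooth by Euler's identity. By the Lang–Weil estimate and Hensel's lemma there is $P$, independent of $c$, such that $I_c$ represents both $1$ and $-1$ over $\mathbb Z_p$ for all $p>P$.

**Small primes.** Since $D_L$ is squarefree, $p^2$ cannot divide both $m_\beta(0)$ and $m_\beta(p)$. So we can choose $c_0\in\beta+\mathbb Z$ such that $p^2\nmid\operatorname{Nm}(1+4c_0)$ for all $p\le P$. As $R_{c_0}=\mathbb Z[y]$, we have $I_{c_0}(y)=\varepsilon\in\{\pm1\}$.

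Require $c\equiv c_0$ modulo a sufficiently high power of $P!$. Then $\varepsilon I_c(y)$ is the $N$th power of a unit in $\mathbb Z_p$ for each $p\le P$. Hence $I_c$ represents $\varepsilon$ over every $\mathbb Z_p$.

**The global obstruction.** Choose a prime $\ell>P$ with $\ell\equiv1\pmod4$ such that $D_L$ is a nonresidue modulo $\ell$. Require also $\eta\equiv\ell\pmod{\ell^2}$. If $R_c=\mathbb Z[\alpha]$, then $R_c=\mathcal O_L[\alpha]$, so $2b$ is a unit. Then (13) gives
$$\pm D_L=\prod_{i<j}R_{ij}\equiv\prod_{i<j}(a_i-a_j)^4=(\operatorname{disc}a)^2\pmod\ell,$$
a contradiction.

**Counting.** Let $\Omega$ be a small ball about $1$ in $L\otimes\mathbb R$, and take $\eta\in X^{1/h}\Omega$ subject to the congruences above. Each ideal has $O(1)$ generators in this region. So $O(X/\operatorname{Nm}\mathfrak p^2)$ of these $\eta$ lie in $\mathfrak p^2$, and the elementary squarefree sieve leaves $\gg X$ distinct squarefree ideals $(\eta)$.

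These ideals are the relative discriminants of the fields $L(\sqrt\eta)$, and each field admits at most $h$ embeddings of $L$. We obtain $\gg X$ fields, all of discriminant $O(X)$. ∎
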